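\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\title{An admissible ordinal that has no minimal degree in $L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Computability Theory, $\alpha$-Recursion Theory, Minimal Degrees, Constructibility}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\upto}{{\upharpoonright}}
\newcommand{\concat}{{}^\frown}
\newcommand{\hull}{\mathrm{Hull}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\dom}{\mathrm{dom}}

\begin{document}

\begin{abstract}
In \emph{Minimal $\alpha$-degrees} \cite{shoreMin}, Richard Shore proved that there is a minimal $\alpha$-degree whenever $\alpha$ is $\Sigma_2$-admissible.  The minimal $\alpha$-degree problem asks whether admissibility alone suffices, and its standard test case is $\aleph_\omega^L$.  We show that the answer is no: in $L$ there is no minimal $\aleph_\omega$-degree.  More precisely, in $L$ an infinite cardinal has a minimal degree if and only if it is $\Sigma_2$-admissible.
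\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of minimal degrees in recursion theory on an admissible ordinal $\alpha$.  Informally, this is the theory obtained by letting computations run for any number of steps below $\alpha$.  A nonzero degree is minimal if the only degree strictly below it is zero.  Precise definitions appear in Section \ref{preliminaries}.

In 1956, Spector constructed a minimal Turing degree \cite{spector}.  MacIntyre lifted the result to countable admissible ordinals and to the regular cardinals of $L$ \cite{macintyre}.  Shore proved it for all $\Sigma_2$-admissible ordinals \cite{shoreMin}, and Maass for all admissible ordinals whose $\Sigma_2$ cofinality is at least their $\Sigma_2$ projectum \cite{maass}.  Whether it holds for every admissible ordinal is the minimal $\alpha$-degree problem.  To our knowledge, it has remained open since the early 1970s, even for $\alpha = \aleph_\omega$ in $L$; see \cite{chong, sacksBook}.  The nearest negative result we know is Friedman's theorem that, in $L$, the $\aleph_{\omega_1}$-degrees above $\mathbf 0'$ are well-ordered \cite{friedman}.

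Our construction resembles the device with which Beros built a DNC function that computes no effectively bi-immune set \cite{beros}.  He commits several witnesses and holds another in reserve.  If the opponent's computations accept a selection from the committed witnesses, the reserved witness copies that selection and wins.  If they never do, one of the committed witnesses wins, and which one depends on the oracle.  Our witnesses are potential reductions to a given set, and the choice among them can be absorbed into a single parameter.  Beros sorts strings by the selection they accept and then counts.  We sort them by their first-order types, and condensation takes the place of counting.  The outcome is the following theorem.

\begin{Theorem}\label{mainResult}
Assume $V=L$, and let $\alpha$ be an infinite cardinal that is not $\Sigma_2$-admissible, such as $\aleph_\omega$.  Then every nonzero $\alpha$-degree is the join of two strictly smaller $\alpha$-degrees.  In particular, there is no minimal $\alpha$-degree.
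\end{Theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{preliminaries}

Until Section \ref{conclusion}, we assume $V=L$ and fix $\alpha$ as in Theorem \ref{mainResult}.  The failure of $\Sigma_2$-admissibility means that there are $\nu<\alpha$ and a function $G:\nu\to\alpha$ that has unbounded range and is $\Sigma_2$ over $L_\alpha$, with parameters.  For $\aleph_\omega$, one may take $\nu=\omega$ and $G(n)=\aleph_n$.  Note that $\alpha$ is singular, and so is an uncountable limit cardinal.

Our reference for $\alpha$-recursion theory is \cite{sacksBook}.  A set is \emph{$\alpha$-finite} if it belongs to $L_\alpha$.  It is \emph{$\alpha$-r.e.}\ if it is $\Sigma_1$ over $L_\alpha$, and \emph{$\alpha$-recursive} if it is $\Delta_1$ over $L_\alpha$, with parameters allowed in both cases.  A partial function is $\alpha$-recursive if its graph is $\alpha$-r.e.  By admissibility, these functions are closed under transfinite recursion and map $\alpha$-finite subsets of their domains onto $\alpha$-finite sets.  Under our assumptions, the $\alpha$-finite sets are those of hereditary cardinality less than $\alpha$.  Hence every subset of an $\alpha$-finite set is $\alpha$-finite and, by GCH, so is the set of all functions between two $\alpha$-finite sets.

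A \emph{string} is a function $\sigma$ from an ordinal $|\sigma|<\alpha$ into $\{0,1\}$.  Every string is $\alpha$-finite.  We identify subsets of $\alpha$ with their characteristic functions and write $\preceq$ for the initial segment relation.  A subset of $\alpha$ is $\alpha$-recursive exactly when the set of strings that it extends is $\alpha$-r.e.  Let $\{W_e\}_{e<\alpha}$ be the standard enumeration of the $\alpha$-r.e.\ sets, given by a $\Sigma_1$ formula without parameters.

\begin{Definition}
Let $u$ and $\sigma$ be strings, $e<\alpha$ and $A,B\subseteq\alpha$.
\begin{enumerate}
\item We say that $u$ \emph{accepts $\sigma$ for $e$} if $(u',\sigma)\in W_e$ for some $u'\preceq u$.  It does so \emph{by stage $t$} if $u,\sigma,e\in L_t$ and $L_t$ satisfies a fixed $\Sigma_1$ formula expressing this.

\item We say that $e$ \emph{reduces $A$ to $B$} if the strings accepted for $e$ by initial segments of $B$ are exactly the strings $\sigma\preceq A$.  If there is such an $e$, we write $A\leq_\alpha B$.

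\item A function $g$ from an $\alpha$-finite set into $\alpha$ is \emph{computed by $A$} if there is an $\alpha$-r.e.\ set $W$ such that $g(k)=t$ exactly when $(u,k,t)\in W$ for some $u\preceq A$.  The set $A$ is \emph{hyperregular} if every such function has bounded range.
\end{enumerate}
\end{Definition}

Because all strings are $\alpha$-finite, these agree with the usual definitions of $\leq_\alpha$ and hyperregularity.  The \emph{$\alpha$-degrees} are the equivalence classes induced by $\leq_\alpha$, and the zero degree consists of the $\alpha$-recursive sets.

We need four standard facts about $L$; see \cite[Chapter II]{devlin} and \cite{jensen}.  Here $\gamma$ ranges over limit ordinals greater than $\omega$.

\begin{enumerate}[(L1)]
\item The map $\xi\mapsto L_\xi$, the order $<_L$ and the satisfaction relation for structures in $L_\gamma$ are $\Delta_1$ over $L_\gamma$, uniformly in $\gamma$ and without parameters.

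\item There is a $\Sigma_1$ Skolem function $h_\gamma$ for $L_\gamma$, defined by the same parameter-free $\Sigma_1$ formula for every $\gamma$.  For $X\subseteq L_\gamma$, let $\hull_\gamma(X)$ be the set of values $h_\gamma(i,\vec a)$, where $i\in\omega$ and $\vec a$ is a finite tuple from $X$.  This is the least $\Sigma_1$-elementary substructure of $L_\gamma$ containing $X$.  Its members are the unique solutions in $L_\gamma$ of $\Sigma_1$ formulas with parameters in $X$.  Moreover, every member of $L_\gamma$ lies in the hull of a finite set of ordinals.

\item Every $\Sigma_1$-elementary substructure of $L_\gamma$ collapses to $L_\eta$ for some limit ordinal $\eta$ with $\omega<\eta\leq\gamma$.

\item If $\kappa\leq\gamma$ is an uncountable cardinal, then $L_\kappa$ is $\Sigma_1$-elementary in $L_\gamma$ and contains every set of hereditary cardinality less than $\kappa$.
\end{enumerate}

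%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Technical Definitions and Three Lemmas}

The first lemma puts the failure of $\Sigma_2$-admissibility into the form that the construction uses.

\begin{Lemma}\label{clock}
There are uniformly $\alpha$-recursive sets $Z_m\subseteq\alpha$, for $m<\nu$, such that each $Z_m$ is bounded and $\bigcup_{m<\nu}Z_m$ is unbounded.
\end{Lemma}

\begin{proof}
Since $G$ is $\Sigma_2$, there is a $\Delta_0$ formula $\varphi$, with parameters, that has the following property.  For each $m<\nu$, some $w\in L_\alpha$ satisfies $(\forall z\in L_\alpha)\varphi(m,w,z)$, and every such $w$ is a pair with first coordinate $G(m)$.  Let $y_m$ be least such that $L_{y_m}$ contains such a $w$.  Then $y_m>G(m)$.

Let $y_m(t)$ be the least $\xi<t$ such that $(\exists w\in L_\xi)(\forall z\in L_t)\varphi(m,w,z)$, and let $y_m(t)=t$ if there is none.  This function of $m$ and $t$ is $\alpha$-recursive, and $y_m(t)\leq\min\{t,y_m\}$.  By $\Sigma_1$ collection, $y_m(t)=y_m$ for all sufficiently large $t$.  Put
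\[
Z_m=\{t: (\forall s<t)\ y_m(s)<y_m(t)\}.
\]
The least $t$ with $y_m(t)=y_m$ is the greatest element of $Z_m$, and it exceeds $G(m)$.
\end{proof}

The second lemma says that a finitely generated hull cannot gain a generator without gaining a subset of $\omega$.  The rigidity argument in its proof is the familiar one behind solidity of the standard parameter; compare \cite{schindlerZeman}.

\begin{Lemma}\label{hull}
Let $t>\omega$ be a limit ordinal and $q,x\in L_t$.  If every subset of $\omega$ that belongs to $\hull_t(\{q,x\})$ belongs to $\hull_t(\{q\})$, then $x\in\hull_t(\{q\})$.
\end{Lemma}

\begin{proof}
Write $M=\hull_t(\{q\})$ and $N=\hull_t(\{q,x\})$.  Let $L_\gamma$ and $L_{\gamma'}$ be their transitive collapses, so that $\gamma\leq\gamma'$.  Both collapses fix subsets of $\omega$.  Since $L_\gamma$ is the hull of a single element, some partial map from $\omega$ onto $L_\gamma$ is definable over $L_\gamma$.  Diagonalizing, we obtain a subset of $\omega$ in $L_{\gamma+1}\setminus L_\gamma$.  If $\gamma<\gamma'$, this set would belong to $N$ and not to $M$.  Hence $\gamma=\gamma'$, and the inclusion of $M$ in $N$ induces a $\Sigma_1$-elementary map $\pi:L_\gamma\to L_\gamma$.  We show that $\pi$ is the identity, from which $M=N$ follows.

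Well-order the finite subsets of $\gamma$ by letting $p<^*p'$ when the greatest element of their symmetric difference lies in $p'$.  By (L2), there is a finite $p\subseteq\gamma$ with $\hull_\gamma(p)=L_\gamma$.  Take the $<^*$-least one.  If $\pi$ fixes every member of $p$, then $\pi$ is the identity.  So suppose that $\zeta$ is the greatest member of $p$ moved by $\pi$.  Then $\pi(\zeta)>\zeta$, and $\pi$ fixes $r=p\setminus(\zeta+1)$.

Collapse $\hull_\gamma(\zeta\cup r)$ to $L_\eta$, and let $\bar r$ be the image of $r$.  The collapse fixes every ordinal below $\zeta$, so $L_\eta=\hull_\eta(\zeta\cup\bar r)$.  We claim that $\eta<\gamma$.  If not, there is a finite $a\subseteq\zeta$ with $p\subseteq\hull_\gamma(a\cup\bar r)$, and so $\hull_\gamma(a\cup\bar r)=L_\gamma$.  If $\bar r=r$, the greatest ordinal at which $a\cup\bar r$ and $p$ differ is $\zeta$.  If $\bar r\neq r$, it is the greatest member of $r$ lowered by the collapse.  In both cases $a\cup\bar r<^*p$, contrary to the choice of $p$.

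Thus $L_\eta\in L_\gamma$.  For each $\Sigma_1$ formula $\varphi$, the structure $L_\gamma$ satisfies the $\Pi_1$ statement
\[
(\forall\vec\xi<\zeta)\big(\varphi(\vec\xi,r)\rightarrow\varphi^{L_\eta}(\vec\xi,\bar r)\big).
\]
Applying $\pi$, we find that for all $\vec\xi<\pi(\zeta)$,
\begin{equation}\label{transfer}
L_\gamma\models\varphi(\vec\xi,r)\quad\Longrightarrow\quad L_{\pi(\eta)}\models\varphi(\vec\xi,\pi(\bar r)).
\end{equation}
Because $p\subseteq\pi(\zeta)\cup r$, every ordinal below $\gamma$ has the form $h_\gamma(i,\langle\vec\xi,r\rangle)$ with $\vec\xi<\pi(\zeta)$.  Send it to $h_{\pi(\eta)}(i,\langle\vec\xi,\pi(\bar r)\rangle)$.  The assertions that a value of the Skolem function is an ordinal, that two values are equal, and that one value is less than another are all $\Sigma_1$.  So, by \eqref{transfer}, this is a well-defined, strictly increasing map from $\gamma$ into $\pi(\eta)$.  That is impossible, since $\pi(\eta)<\gamma$.
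\end{proof}

Next we sort the strings into at most $\aleph_1$ classes.

\begin{Definition}
Let $s<\alpha$ be a limit ordinal, $q\in L_s$ and $\sigma$ a string.  Let $\delta(\sigma,s)$ be the least limit ordinal $\delta>s$ with $\sigma\in L_\delta$.  The \emph{type} $\tp_{q,s}(\sigma)\subseteq\omega$ is the set of G\"odel numbers of the first-order formulas $\varphi$ such that $L_{\delta(\sigma,s)}\models\varphi(q,s,\sigma)$.
\end{Definition}

The following definition describes a search in $\omega$ rounds that uses no oracle.  The types used in each round depend on the stage at which the previous round ended.

\begin{Definition}\label{def-list}
A \emph{list} is a pair $q=(\beta,K)$, where $\beta<\alpha$ and $K$ is an $\alpha$-finite function with values $K(k)=(e_k,u_k,n_k,\tau_k)$.  Here $e_k<\alpha$, $u_k$ is a string, $n_k\in\omega$ and $\tau_k\subseteq\omega$.  We attach ordinals $t_0<t_1<\cdots$ to $q$ as follows.

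Let $t_0$ be the least limit ordinal above $\omega$ with $q\in L_{t_0}$.  Suppose that $t_n$ is defined and that $t$ is a limit ordinal with $t_n<t<\alpha$.  A triple $(k,u,\sigma)\in L_t$ is an \emph{$n$-selection at $t$} if
\begin{enumerate}
\item $k\in\dom(K)$, $n_k=n$ and $u$ is a string extending $u_k$,
\item $\sigma$ is a string of length $\beta$ that $u$ accepts for $e_k$ by stage $t$, and
\item $\delta(\sigma,t_n)<t$ and $\tp_{q,t_n}(\sigma)=\tau_k$.
\end{enumerate}
Let $t_{n+1}$ be the least $t$ at which there is an $n$-selection, if there is such a $t$.  The $<_L$-least $n$-selection at $t_{n+1}$ is \emph{the $n^{th}$ selection of $q$}, and $\sigma_n$ denotes its last coordinate.
\end{Definition}

Note that $t_0>\beta$.  The ordinal $t_n$ and the $n^{th}$ selection are partial $\alpha$-recursive functions of $q$ and $n$.  Given $q$, $n$ and $t_n$, we can decide whether a given $t$ is $t_{n+1}$.  If every $t_n$ is defined, then $\sup_n t_n<\alpha$ by admissibility.

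Many strings may share a type.  Nevertheless, a search that finds the type of a string in every round must find the string itself.

\begin{Lemma}\label{identify}
Let $q$ be a list for which every $t_n$ is defined, and let $x$ be a string such that $\tp_{q,t_n}(x)=\tp_{q,t_n}(\sigma_n)$ for all $n$.  Then $\sigma_n=x$ for all but finitely many $n$.
\end{Lemma}

\begin{proof}
Let $t=\sup_n t_n$ and $\theta_n=\tp_{q,t_n}(\sigma_n)$.  Consider any limit ordinal $\gamma\geq t$.  By (L1), $t_0\in\hull_\gamma(\{q\})$.  Being an $n$-selection at $s$ is a first-order property over $L_s$ in the parameters $q$ and $t_n$, uniformly in $s$.  So, by (L1) again, $t_{n+1}$ and the $n^{th}$ selection $(k,u,\sigma_n)$ are $\Sigma_1$-definable in $L_\gamma$ from $q$ and $t_n$.  Since $\theta_n=\tau_k$, induction on $n$ gives
\begin{equation}\label{inHull}
t_n,\ \theta_n\in\hull_\gamma(\{q\})\qquad\mbox{for all $n$ and all limit $\gamma\geq t$.}
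\end{equation}

We first check that $x\in L_t$.  Otherwise $\delta=\delta(x,t_0)$ exceeds $t$, and \eqref{inHull} shows that $\theta_0$ is definable in $L_\delta$ from $q$.  But $\theta_0$ is the theory of $(L_\delta,\in,q,t_0,x)$, so this contradicts Tarski's theorem on the undefinability of truth.  Therefore, for all large $n$, we have $x\in L_{t_n}$ and $\delta(x,t_n)=t_n+\omega<t$.

Let $y\subseteq\omega$ belong to $\hull_t(\{q,x\})$.  Then $y$ is the unique solution in $L_t$ of some $\Sigma_1$ formula $\varphi(v,q,x)$.  For large $n$, it is also a solution in $L_{t_n+\omega}$, and it is the only one there because $\Sigma_1$ formulas persist upward.  For such $n$, we have $i\in y$ exactly when $L_{t_n+\omega}\models(\exists v)(\varphi(v,q,x)\wedge i\in v)$.  Hence $y$ is Turing reducible to $\theta_n$, and $y\in\hull_t(\{q\})$ by \eqref{inHull}.

Lemma \ref{hull} now yields $x\in\hull_t(\{q\})$.  As before, there is a $\Sigma_1$ formula $\psi$ such that, for all large $n$, $x$ is the unique solution of $\psi(v,q)$ in $L_{t_n+\omega}$.  For such $n$, the type of $x$ records that $\psi(x,q)$ holds and that there is no limit ordinal above $t_n$.  The string $\sigma_n$ has the same type.  So $\delta(\sigma_n,t_n)=t_n+\omega$ and $L_{t_n+\omega}\models\psi(\sigma_n,q)$, whence $\sigma_n=x$.
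\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of the Theorem}\label{proof}

We now have what is needed to split an arbitrary nonzero degree.

\begin{proof}[Proof of Theorem \ref{mainResult}]
Fix $A\subseteq\alpha$ that is not $\alpha$-recursive.  If $\rho$ is a string or a subset of $\alpha$, let $\rho^{(0)}=\rho$, and let $\rho^{(1)}$ be the bitwise sum modulo $2$ of $\rho$ and $A\upto\dom(\rho)$.  Each of these operations is its own inverse.  We shall find $B\leq_\alpha A$ that meets, for all $e<\alpha$ and $j<2$, the requirement
\[
R_{e,j}:\quad e\mbox{ does not reduce $A$ to $B^{(j)}$.}
\]
Then $B^{(0)}$ and $B^{(1)}$ lie strictly below $A$.  Their bitwise sum is $A$, so their join has the degree of $A$, which proves the theorem.

We first dispose of the case in which $A$ is not hyperregular.  An \emph{$e$-split above $u$} is a quadruple $(v_0,\sigma_0,v_1,\sigma_1)$ of strings such that each $v_\ell$ extends $u$ and accepts $\sigma_\ell$ for $e$, and $\sigma_0$ and $\sigma_1$ are incomparable.  Define increasing strings $\rho_i$, for $i<\alpha$, starting from the empty string and taking unions at limits.  Let $i=2\cdot e+j$.  If there is no $e$-split above $\rho_i^{(j)}$, put $\rho_{i+1}=\rho_i\concat 0$.  Otherwise, take the $<_L$-least one, take the least $\ell$ with $\sigma_\ell\not\preceq A$, and put $\rho_{i+1}=v_\ell^{(j)}\concat 0$.

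If $\kappa<\alpha$ is regular and uncountable, then (L4) and induction show that $\rho_i\in L_\kappa$ for every $i<\kappa$.  Also, any split used at such a step lies in $L_\kappa$ and is seen to be a split by stage $\kappa$.  So all the $\rho_i$ are strings, and $B=\bigcup_i\rho_i$ has length $\alpha$.  Moreover, for infinite $i$, we can compute $\rho_i$ from $i$ and $A\upto t$ whenever $t\geq|i|^+$, by confining the searches to $L_t$.

Let $g$ be a function with $\alpha$-finite domain and unbounded range that is computed by $A$.  The set of pairs $(k,k')$ such that $g(k)$ is infinite and $|g(k)|^+\leq g(k')$ is $\alpha$-finite.  With this set as a parameter, $A$ enumerates arbitrarily long initial segments $\rho_{g(k)}$ of $B$.  Thus $B\leq_\alpha A$.  If $e$ reduced $A$ to $B^{(j)}$, there could be no $e$-split above $\rho_{2\cdot e+j}^{(j)}$.  The strings accepted for $e$ by extensions of that string would then be exactly the initial segments of $A$, making $A$ $\alpha$-recursive.  So every requirement is met.

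From now on, assume that $A$ is hyperregular.  We use a priority argument with strategies $S_m$, for $m<\nu$.  Each strategy handles a block of requirements, as in Shore's blocking method \cite{shoreSplit}.  The construction maintains the following objects.

\begin{itemize}
\item Each $S_m$ has a current \emph{outcome} $o(m)$ in $\Lambda=2\times\omega\times\mathcal P(\omega)$.  The three coordinates of an outcome are its \emph{parity}, its \emph{round} and its \emph{type}.

\item Let $F$ be the $\alpha$-finite set of all functions from $\nu$ to $\Lambda$.  For each $f\in F$, we build a string $\rho_f$.  It starts out empty and is only ever extended, with unions taken at limits.  One of these strings will grow into $B$.

\item A \emph{target} is a triple $(e,f,j)\in\alpha\times F\times 2$.  A strategy \emph{crosses off} this target when it has secured $R_{e,j}$ for every extension of $\rho_f$.
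\end{itemize}

Among the $f$ with $f\upto m=o\upto m$, the strategy $S_m$ releases to lower priority strategies those with $f(m)=o(m)$.  It holds the others in reserve.

\medskip

\textbf{Strategy:}  To \emph{initialize} $S_m$ at stage $t$, we extend by zeros to length $t$ every $\rho_f$ with $f\upto m=o\upto m$, and then go to step \ref{open}.  In each step, $t$ is the current stage.

\begin{enumerate}[1.]
\item \label{open} \emph{Open a cycle.}  Let $s\leq t$ be the stage of the latest initialization of $S_m$.  Let $d$ be the parity of the order type of the set of earlier stages at which $S_m$ opened a cycle.  The domain of $K$ consists of the targets $(e,f,j)$ such that $e<s$, $f\upto m=o\upto m$, $f(m)$ has parity $d$, and $S_m$ has not crossed off $(e,f,j)$ since stage $s$.  For such a target, with $f(m)=(d,n,\tau)$, let
\[
K(e,f,j)=(e,\rho_f^{(j)},n,\tau).
\]
For the duration of the cycle, fix the list $q=(t,K)$, its ordinals $t_n$ and the string $x=A\upto t$.  Begin round $0$.

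\item \label{round} \emph{Begin round $n$.}  Set $o(m)=(d,n,\tp_{q,t_n}(x))$, and wait for stage $t_{n+1}$.  If $t_{n+1}$ is undefined, this stage never comes.

\item \label{compare} At stage $t_{n+1}$, let $(k,u,\sigma_n)$ be the $n^{th}$ selection of $q$, where $k=(e,f,j)$.  If $\tp_{q,t_n}(\sigma_n)=\tp_{q,t_n}(x)$, begin round $n+1$.  Otherwise, go to step \ref{copy}.

\item \label{copy} Replace $\rho_f$ by $u^{(j)}$, cross off $k$, and open a new cycle.
\end{enumerate}

We say that $S_m$ \emph{acts} at a stage if it begins a round at that stage.  In particular, it acts whenever it is initialized or opens a cycle.

\medskip

\textbf{Construction:}  At stage $t<\alpha$, we visit the strategies in increasing order of index.  To $S_m$ we apply the first of the following rules that fits.

\begin{enumerate}[(a)]
\item Initialize $S_m$ if $t=0$, if $t\in Z_m$, if some $S_{m'}$ with $m'<m$ has acted at stage $t$, or if $t$ is a limit of stages at which $S_m$ was initialized.  Here $Z_m$ is given by Lemma \ref{clock}.

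\item If $t$ is a limit of stages at which $S_m$ acted, then $S_m$ opens a new cycle.

\item Otherwise, $S_m$ is waiting in the round $n$ that it began when it last acted.  If $t=t_{n+1}$, it carries out step \ref{compare}.  If not, it does nothing.
\end{enumerate}

The stages at which $S_m$ is initialized form a closed set, as do those at which it acts.  So the references to its latest initialization and its last action make sense.

\medskip

\textbf{Verification:}  Any change in $o\upto m$ initializes $S_m$.  Hence $S_m$ only ever alters a string $\rho_f$ when $f\upto m$ equals the current value of $o\upto m$.  Applied to the strategies of lower priority than $S_m$, this gives the following.

\begin{itemize}
\item[$(*)$] A strategy $S_{m'}$ with $m'>m$ can alter $\rho_f$ only while $o(m)=f(m)$.
\end{itemize}

Suppose that $S_m$ reaches step \ref{copy} in round $n$ with the target $(e,f,j)$.  Then $f(m)$ has round $n$ and type $\tp_{q,t_n}(\sigma_n)\neq\tp_{q,t_n}(x)$.  So $f(m)$ has not been the outcome of $S_m$ at any time during this cycle.  No strategy of higher priority has acted since the cycle was opened, and so, by $(*)$, $\rho_f$ has not changed since then.  Therefore $u\succeq\rho_f^{(j)}$, and step \ref{copy} does extend $\rho_f$.  Afterwards, $\rho_f^{(j)}=u$ accepts $\sigma_n$ for $e$.  Since $\sigma_n$ has the length of $x$ and differs from $x$, it is not an initial segment of $A$.  Thus $R_{e,j}$ holds for every $B$ extending the new $\rho_f$.

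At stage $t$, every $\rho_f$ has length at most $t$, and only $A\upto t$ is consulted.  The construction is a transfinite recursion whose steps are $\alpha$-recursive operations on $\alpha$-finite objects.  Consequently, a single $\alpha$-recursive function takes $A\upto t$ to the complete record of the construction through stage $t$.

Let $E_m$, for $m\leq\nu$, be the set of stages at which some $S_{m'}$ with $m'<m$ acts.

\medskip

\textit{Claim:  If $m<\nu$ and $E_m$ is bounded in $\alpha$, then so is $E_{m+1}$.}

Since $E_m\cup Z_m$ is bounded, there is a last stage $s_m$ at which $S_m$ is initialized.  No strategy of higher priority acts after $s_m$.  The targets that $S_m$ crosses off after $s_m$ form a subset of $s_m\times F\times 2$, and hence an $\alpha$-finite set.  Each of them is crossed off just once after $s_m$, and $A$ computes the stage at which this happens.  By hyperregularity, there is a stage $s^*>s_m$ from which point on $S_m$ never reaches step \ref{copy}.

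Suppose, for a contradiction, that $S_m$ acts at unboundedly many stages.  Then every cycle in progress after $s^*$ passes through all of its rounds.  By rule (b), the next cycle opens at the stage $\sup_n t_n<\alpha$.  Consider consecutive cycles opened at stages $\beta$ and $\beta'$, where $s^*<\beta<\beta'$.  Let $q$ and $q'$ be their lists, and let $d$ and $1-d$ be their parities.  We show how to compute $A\upto\beta'$ from $A\upto\beta$.

From $A\upto\beta$, we obtain the record through stage $\beta$.  This includes $q$, from which we compute $\beta'=\sup_n t_n$.  It also determines the targets in $q'$, because $s_m$, $o\upto m$ and the set of targets crossed off by $S_m$ no longer change.  Let $(e,f,j)$ be one of these targets.  Then $f(m)$ has parity $1-d$, whereas $o(m)$ has parity $d$ throughout the earlier cycle.  By $(*)$, $\rho_f$ is the same when the later cycle opens as it was at the end of stage $\beta$.  In particular, its length is at most $\beta$, and $\rho_f^{(j)}$ can be computed from $A\upto\beta$.  We have now computed all of $q'$.

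In the later cycle, the types compared at step \ref{compare} agree in every round.  By Lemma \ref{identify}, $A\upto\beta'$ is the eventual value of the strings $\sigma_n$ attached to $q'$.  This $\omega$-sequence is $\alpha$-finite and can be computed from $q'$, and so can its eventual value.

We thus have one partial $\alpha$-recursive function that takes $A\upto\beta$ to $A\upto\beta'$ for all such $\beta$ and $\beta'$.  Fix a stage $\beta_0>s^*$ at which $S_m$ opens a cycle.  Iterate the function starting from the parameter $A\upto\beta_0$, and take unions at limits.  By induction on $\xi<\alpha$, the $\xi^{th}$ iterate is $A\upto\beta_\xi$ for a stage $\beta_\xi\geq\xi$ at which $S_m$ opens a cycle.  Indeed, at a limit $\xi$, admissibility keeps the supremum of the earlier stages below $\alpha$, and rule (b) opens a cycle there.  So $A$ is $\alpha$-recursive.  This contradiction proves the claim.

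\medskip

The set $E_\nu$ contains every $Z_m$ and is therefore unbounded.  Let $\mu\leq\nu$ be least such that $E_\mu$ is unbounded.  Since $E_0$ is empty, the claim shows that $\mu$ is a limit ordinal.  For $m<\mu$, the strategy $S_m$ has a last initialization, at a stage $s_m\geq\sup E_m$, and a last action, which sets its final outcome.  The stages $s_m$ are unbounded in $\alpha$, because $E_\mu=\bigcup_{m<\mu}E_m$.

Choose $f\in F$ such that $f(m)$ is the final outcome of $S_m$ for every $m<\mu$.  When $S_m$ is initialized at stage $s_m$, we have $o\upto m=f\upto m$, so $\rho_f$ is extended to length $s_m$.  Hence the union $B$ of the successive values of $\rho_f$ has length $\alpha$.  Since $f$ is $\alpha$-finite, we may use it as a parameter and read the value of $\rho_f$ at stage $t$ from $A\upto t$.  Thus $B\leq_\alpha A$.

Finally, fix $e<\alpha$ and $j<2$.  Choose $m<\mu$ with $e<s_m$, and let $k=(e,f,j)$.

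\textit{Case 1:}  $S_m$ crosses off $k$ after stage $s_m$.  Then $R_{e,j}$ holds, by our analysis of step \ref{copy}.

\textit{Case 2:}  $S_m$ does not cross off $k$ after stage $s_m$.  Let $q=(\beta,K)$ and $x=A\upto\beta$ belong to the last cycle of $S_m$, and let $n$ be the round in which it waits forever.  Then $t_{n+1}$ is undefined.  Since $f(m)$ is the outcome set in that round, $k\in\dom(K)$ and
\[
K(k)=(e,u_k,n,\tp_{q,t_n}(x)),
\]
where $u_k\preceq B^{(j)}$.  If $e$ reduced $A$ to $B^{(j)}$, some string $u$ with $u_k\preceq u\preceq B^{(j)}$ would accept $x$ for $e$.  Then $(k,u,x)$ would be an $n$-selection at every sufficiently large limit stage, and $t_{n+1}$ would be defined.  So $R_{e,j}$ holds in this case as well.

The set $B$ is reducible to $A$ and meets every requirement, which completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Conclusion}\label{conclusion}

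We now drop the standing assumptions of Section \ref{preliminaries}.  Among cardinals, the hypothesis on $\alpha$ in Theorem \ref{mainResult} is the best possible, as the following theorem shows.

\begin{Theorem}[Spector \cite{spector} for $\alpha=\omega$; Shore \cite{shoreMin}]\label{shore}
If $\alpha$ is $\Sigma_2$-admissible, then there is a minimal $\alpha$-degree.
\end{Theorem}

\begin{Corollary}
Let $\alpha$ be an infinite cardinal of $L$.  Some constructible set has minimal $\alpha$-degree if and only if $\alpha$ is $\Sigma_2$-admissible.  In particular, no constructible set has minimal $\aleph_\omega^L$-degree.
\end{Corollary}

\begin{proof}
The relation $\leq_\alpha$ is absolute between $L$ and $V$, and every set reducible to a constructible set is constructible.  So it suffices to apply Theorems \ref{mainResult} and \ref{shore} inside $L$.
\end{proof}

Sacks showed that there is a minimal Turing degree below $\mathbf 0'$ \cite{sacksMin}.  The analogue of his theorem already fails at a countable ordinal, provably in ZFC.

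\begin{Corollary}
There is a countable admissible ordinal $\alpha$ such that no set definable over $L_\alpha$ has minimal $\alpha$-degree.  In particular, there is no minimal $\alpha$-degree below $\mathbf 0'$.
\end{Corollary}

\begin{proof}
Let $\lambda=\aleph_\omega^L$, and let $L_\alpha$ be the collapse of a countable elementary substructure of $L_\lambda$.  Then $\alpha$ is admissible and $L_\alpha$ satisfies full separation.  So all proper initial segments of a definable subset of $\alpha$ are $\alpha$-finite, and the description of $\leq_\alpha$ in Section \ref{preliminaries} is valid for definable sets.

Fix a formula, and consider the following assertion: for every choice of parameters, if the set $A$ of ordinals defined by the formula is not recursive, then some $B$ reducible to $A$ meets all the requirements $R_{e,j}$.  This is a first-order sentence, since $B$ can be specified by an index.  It holds in $L_\lambda$ by Section \ref{proof}, and therefore it holds in $L_\alpha$.  The last statement follows because every set reducible to $\mathbf 0'$ is definable over $L_\alpha$.
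\end{proof}

We close by noting that the assumption $V=L$ cannot simply be removed from Theorem \ref{mainResult}.  MacIntyre proved that there is a minimal $\alpha$-degree for every countable admissible $\alpha$ \cite{macintyre}, and $\aleph_\omega^L$ can be made countable by forcing.  The existence of a minimal $\aleph_\omega^L$-degree is therefore independent of ZFC.

\begin{thebibliography}{99}

\bibitem{beros} A.~A. Beros, \emph{A DNC function that computes no effectively bi-immune set}, Arch. Math. Logic \textbf{54} (2015), 521--530.

\bibitem{chong} C.~T. Chong, \emph{Generic sets and minimal $\alpha$-degrees}, Trans. Amer. Math. Soc. \textbf{254} (1979), 157--169.

\bibitem{devlin} K.~J. Devlin, \emph{Constructibility}, Springer, 1984.

\bibitem{friedman} S.~D. Friedman, \emph{Negative solutions to Post's problem, II}, Ann. of Math. \textbf{113} (1981), 25--43.

\bibitem{jensen} R.~B. Jensen, \emph{The fine structure of the constructible hierarchy}, Ann. Math. Logic \textbf{4} (1972), 229--308.

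\bibitem{maass} W.~Maass, \emph{On minimal pairs and minimal degrees in higher recursion theory}, Arch. Math. Logik Grundlagenforsch. \textbf{18} (1977), 169--186.

\bibitem{macintyre} J.~M. MacIntyre, \emph{Minimal $\alpha$-recursion theoretic degrees}, J. Symbolic Logic \textbf{38} (1973), 18--28.

\bibitem{sacksMin} G.~E. Sacks, \emph{A minimal degree less than $\mathbf 0'$}, Bull. Amer. Math. Soc. \textbf{67} (1961), 416--419.

\bibitem{sacksBook} G.~E. Sacks, \emph{Higher Recursion Theory}, Springer, 1990.

\bibitem{schindlerZeman} R.~Schindler and M.~Zeman, \emph{Fine structure}, in Handbook of Set Theory, Springer, 2010, 605--656.

\bibitem{shoreMin} R.~A. Shore, \emph{Minimal $\alpha$-degrees}, Ann. Math. Logic \textbf{4} (1972), 393--414.

\bibitem{shoreSplit} R.~A. Shore, \emph{Splitting an $\alpha$-recursively enumerable set}, Trans. Amer. Math. Soc. \textbf{204} (1975), 65--77.

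\bibitem{spector} C.~Spector, \emph{On degrees of recursive unsolvability}, Ann. of Math. \textbf{64} (1956), 581--592.

\end{thebibliography}

\end{document}
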